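\documentclass[reqno]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\renewcommand\labelenumi{(\roman{enumi})}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\fB}{\mathfrak B}
\newcommand{\ax}{\mathbf e}
\newcommand{\lap}{\lessapprox}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
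\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lip}{Lip}

\title[Mixing estimates for BV vector fields]{Mixing estimates for BV vector fields via rigid fronts and anisotropic Sobolev inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that divergence-free vector fields in $L^1_tBV_x$ on $\T^d$, $d\ge3$, propagate logarithmic regularity of every order $\alpha<\frac{3d}{6d-1}$. As a consequence, mixing to scale $\eps$ costs total variation at least $c|\log\eps|^\alpha$. In three dimensions every $\alpha<9/17$ is admissible.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $b$ be a divergence-free vector field on the torus. Ambrosio's extension \cite{A04} of the DiPerna-Lions theory \cite{DPL89} shows that bounded solutions of
\begin{equation}\label{Tr}
\partial_tu_t+b_t\cdot\nabla u_t=0\qquad\text{in }[0,1]\times\T^d \tag{Tr}
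\end{equation}
are unique, and are carried by a measure preserving flow $X$, as soon as the cost
\[
\cK(b)\coloneqq\int_0^1|Db_t|(\T^d)\di t
\]
is finite. The theorem does not say how much $X$ can mix at a given cost.

Fix $\kappa\in(0,1/2)$. We say that $b$ \emph{mixes to scale $\eps$} if the image under $X_1$ of the half torus $\{0\le x_1<1/2\}$ fills a fraction between $\kappa$ and $1-\kappa$ of every ball of radius $\eps$. Bressan \cite{Br03} conjectured that this forces $\cK(b)\ge c|\log\eps|$. Such a bound holds when $\nabla b$ is measured in $L^p$ with $p>1$ \cite{CDL08} or in the Hardy space \cite{HSSS18}, and it holds for shear flows \cite{Co23}. For $p>1$ it reflects the propagation of a logarithm of a derivative \cite{Le18,BN21}.

The conjecture was recently disproved by Bou-Rabee and Cooperman \cite{BRC26}, who mix at cost $O(|\log\eps|/\log|\log\eps|)$ and leave the optimal rate open. In the opposite direction, the only general result we know of is due to Huysmans and Said \cite{HS25}, who bound $1/\eps$ by a tower of exponentials. This leaves open whether the cost is at least some power of $|\log\eps|$, and whether $BV$ fields propagate logarithmic regularity of any positive order. We answer both questions affirmatively, with an exponent larger than $1/2$. The main estimate concerns the flow.

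\begin{theorem}\label{thm:flow}
Let $d\ge3$ and $0<\alpha<\frac{3d}{6d-1}$. There is $h_0=h_0(d,\alpha)>0$ such that, for every divergence-free $b\in L^1([0,1];BV(\T^d;\mathbb R^d))$ and every $0<|h|<h_0$,
\begin{equation}\label{eq:main}
\big|\big\{x\in\T^d:\dist(X_1(x+h),X_1(x))>|h|^{1/2}\big\}\big|\le\frac{\cK(b)}{|\log|h||^{\alpha}}.
\end{equation}
\end{theorem}

Regularity and mixing bounds for \eqref{Tr} follow at once.

\begin{theorem}\label{thm:mix}
Let $d,\alpha,h_0,b$ be as above.
\begin{enumerate}
\item If $u$ is the bounded solution of \eqref{Tr} with $u_0\in BV\cap L^\infty$, then for $t\in[0,1]$ and $0<|h|<h_0$
\[
\|u_t(\cdot+h)-u_t\|_{L^1}\le\frac{2\|u_0\|_{L^\infty}\cK(b)}{|\log|h||^{\alpha}}+C(d)|h|^{1/4}\big(\|u_0\|_{L^\infty}+|Du_0|(\T^d)\big).
\]
\item If $b$ mixes to scale $\eps\le\eps_0(d,\alpha,\kappa)$, then $\cK(b)\ge c(\kappa)|\log\eps|^\alpha$.
\end{enumerate}
\end{theorem}

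\begin{remark}
The example of \cite{BRC26} can be regarded as a flow on $\T^3$. The least cost of mixing in three dimensions thus lies between $|\log\eps|^{9/17-o(1)}$ and $C|\log\eps|/\log|\log\eps|$. We do not determine its exact order, and we do not claim that our exponent is optimal.
\end{remark}

Here is an informal account of the proof. A thin shear layer acts on all larger scales at once, and this is the mechanism behind \cite{BRC26}. We bound how often the same strain can be reused. Suppose that many pairs of particles are brought together through $N$ scales at cost $K$. After discarding some pairs, the strain in a typical ball is carried by \emph{intruders}, particles that came from far away to meet their partners, and a unit volume of intruders carries strain at most $K$. At most scales the direction of $\nabla b$ is nearly constant, with a defect $\ell\approx K/N$ per scale. A ball with little strain can then be entered only by a fraction $\ell^{d/(d-1)}$ of intruders. Hence, over $L$ consecutive scales with $(L\ell)^{d/(d-1)}\ll1/K$, the undisturbed region can be eroded only along a Lipschitz front. At one of these scales, all but a fraction $1/L$ of the strain $M$ near the front sits on the front itself. A volume $M/K$ of intruders has to get there, whereas an anisotropic Sobolev inequality allows only $M\ell/\sqrt L$. Thus $\ell\gtrsim\sqrt L/K$, which gives the exponent. The last step is two-dimensional for every $d$, because the direction of the slip along the front is nearly constant in time as well.

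Several ingredients have well-known ancestors. Summing a defect over all scales is the principle of quantitative differentiation \cite{Do85}, which was applied to transport by $W^{1,p}$ fields, $p>1$, in \cite{BCDJ26}. That a concentrated gradient looks like a shear is the content of Alberti's theorem \cite{Al93}, and is central to \cite{A04}. Averages along mollified trajectories appear in \cite{Va10,Ya20}. Our condition on intruders is modeled on Hall's marriage condition \cite{Ha35}.

\section{Quantitative differentiation, in space and in time}\label{sec:qd}

Until Subsection~\ref{subsec:end}, $b$ is divergence-free, continuous in time and smooth in space. We write $\cK=\cK(b)$ and $\mu=|\nabla b|\di x\di t$. After reparametrizing time, $\|\nabla b_t\|_{L^1}\le2\cK$ for all $t$. We fix large numbers $K,N$ with $\cK\le K\le N\le K^2$, a power of two $Q$ comparable to $K^{100}$, and
\[
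\delta\coloneqq Q^{-(d+7)(2d+4)},\qquad d'\coloneqq\frac d{d-1}.
\]
Scales $r$ lie in $[e^{-N},1]$. We fix a radial mollifier $\varphi$, supported in $\overline B_1$ and positive in $B_1$, and set $b^r=\varphi_r*b$. The notation $\lesssim$ hides constants depending only on $d$. For a ball or slab $B$, $kB$ is the concentric dilate. For matrices, $|A|$ is the Frobenius norm and $|A|_*$ is the sum of the singular values.

\subsection{Gradients with almost constant direction}

Put $\mathcal I_r\lambda(z)=\int_{B_r(z)}|z-z'|^{1-d}\lambda(z')\di z'$. We use the classical bound $\|\mathcal I_r\lambda\|_{L^{d',\infty}}\lesssim\|\lambda\|_{L^1}$, and the fact that $L^{d',\infty}$ is normable.

\begin{lemma}\label{lem:dir}
Let $u$ be a smooth divergence-free field, let $|\Sigma|=1$, and let $g,\lambda\ge0$ satisfy
\begin{equation}\label{eq:dir}
|\nabla u|\le g,\qquad|\nabla u-g\Sigma|^2\le4g\lambda .
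\end{equation}
\begin{enumerate}
\item Let $U,P_+,P_-$ be balls of radius at least $cr$, with $2U,P_\pm\subset B_r(x)$. Suppose that, for a unit vector $m$, we have $\pm m\cdot\Sigma(p-z)\ge cr$ for all $z\in2U$ and $p\in P_\pm$. Then
\[
\fint_Ug\le C(c,d)\Big(\frac1r\Big|\fint_{P_+}u-\fint_{P_-}u\Big|+\fint_{B_r(x)}\lambda\Big).
\]
\item If $D\ge1$ and $|\nabla f|\lesssim g/D+D\lambda$, then
\[
\Big|f(z)-\fint_{B_r(z)}f\Big|\lesssim\frac rD\fint_{B_r(z)}g+D\,\mathcal I_r\lambda(z).
\]
\item We have $g|\Tr\Sigma|\lesssim\sqrt{g\lambda}$. If $\psi\in C^1_c$ and $\int g\nabla\psi=\xi n$ with $\xi\ge0$ and $|n|=1$, then $\xi|\Sigma-\Sigma n\otimes n|\lesssim\int|\nabla\psi|\sqrt{g\lambda}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $m\cdot\Sigma q\ge c|q|$, Young's inequality gives $g|q|\le C(c)(m\cdot\nabla u\,q+C(c)\lambda|q|)$. On the broken line $\mathcal P$ from $p_-$ through $z$ to $p_+$ we get
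\[
\int_{\mathcal P}g\le C(c)\Big(m\cdot(u(p_+)-u(p_-))+C(c)\int_{\mathcal P}\lambda\Big).
\]
Average over $p_\pm\in P_\pm$ and $z\in2U$. The averaged length measure has density at most $Cr^{1-d}$, and at least $r^{1-d}/C$ on $U$. This proves (i).

For (ii), choose a unit vector $n$ with $|\Sigma n|\ge d^{-1/2}$. Take $m=\Sigma n/|\Sigma n|$ and $P_\pm=B_{r/(4\sqrt d)}(z\pm rn/2)$, and average with $z$ fixed. The density is now $\lesssim|z-z'|^{1-d}$, so the average of $\int_{\mathcal P}g$ is $\lesssim r\fint_{B_r(z)}g+\mathcal I_r\lambda(z)$. This bounds $f(z)-\fint_{P_+}f$, and Poincar\'e's inequality compares the two means.

For (iii), use $\Tr\nabla u=0$ and $\int(\partial_j\psi\,\partial_ku_i-\partial_k\psi\,\partial_ju_i)=0$, and contract the second identity with $n_j$.
\end{proof}

\subsection{The defect in space}

Define
\[
\lambda_r\coloneqq\varphi_r*|\nabla b^{r/Q}|-|\varphi_r*\nabla b^{r/Q}|+K^4r^{-1}\varphi_r*|b-b^{r/Q}|.
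\]
Since $\|\varphi_r*\varphi_{r'}-\varphi_r\|_{L^1}\lesssim r'/r$, we have $\iint\lambda_r\le\|\nabla b^{r/Q}\|_{L^1}-\|\nabla b^r\|_{L^1}+CK^4Q^{-1}\cK$. The sum over dyadic $r$ telescopes:
\begin{equation}\label{eq:sum}
\sum_r\iint\lambda_r\lesssim\cK\log K.
\end{equation}
On $B_{r/2}(x)$ the field $u=b_t^{r/Q}$ satisfies \eqref{eq:dir} with $g=|\nabla u|$, with $\Sigma$ the direction of $\varphi_r*\nabla u(x)$, and with $\lambda=g-\Sigma:\nabla u$. Moreover
\begin{equation}\label{eq:local}
\fint_{B_{r/2}(x)}\big(\lambda+K^4r^{-1}|b-u|\big)\lesssim\lambda_r(t,x).
\end{equation}
By Lemma~\ref{lem:dir}(ii), there is therefore a function $D_r\ge0$ with
\begin{equation}\label{eq:Dr}
\frac1r\Big|b(z)-\fint_{B_{r/4}(z)}b^{r/Q}\Big|\le C\fint_{B_{r/4}(z)}|\nabla b^{r/Q}|+D_r(t,z),\qquad\fint_{B_{r/4}(x)}D_r\lesssim\lambda_r(t,x).
\end{equation}

\begin{lemma}\label{lem:escape}
Let $\xi(t)$ and $x(t)$ be Lipschitz curves on an interval $J$, with $B_{4\rho}(\xi)\subset B_{r/2}(x)$ and $r\lesssim\rho$. Put $\mathcal E=\int_J\lambda_r(t,x(t))\di t$. Suppose that
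\[
\int_J\Big(\fint_{B_{4\rho}(\xi)}|\nabla b^{r/Q}|+\frac1\rho\Big|\dot\xi-\fint_{B_{4\rho}(\xi)}b^{r/Q}\Big|\Big)\di t\le c(d).
\]
Then the particles $a$ for which $X_t(a)-\xi(t)$ visits $B_{2\rho}$ and oscillates by more than $\rho/100$ on $J$ have measure $\lesssim\rho^d(\mathcal E^{d'}+K^{-4}\mathcal E)$.
\end{lemma}

\begin{proof}
Such a particle travels a distance $\gtrsim\rho$ relative to $\xi$ inside $B_{3\rho}(\xi)$. By Lemma~\ref{lem:dir}(ii) and the hypothesis, the integral of $\mathcal I_\rho\lambda+|b-b^{r/Q}|$ along this part of its path is $\gtrsim\rho$. The flow preserves measure, so by \eqref{eq:local} the two integrals, as functions of $a$, have norms $\lesssim\rho^d\mathcal E$ in $L^{d',\infty}$ and $\lesssim K^{-4}\rho^{d+1}\mathcal E$ in $L^1$.
\end{proof}

\subsection{The defect in time}

Let $\kappa_r(t,x)$ be the supremum of $\fint_B|\nabla b_t|$ over all balls $B\supset B_r(x)$. Summing over dyadic radii gives $\iint\kappa_r\lesssim N\cK$. An \emph{$r$-trajectory} is an integral curve $Y$ of $b^r$. Its \emph{steps} are the maximal dyadic intervals $I\subset[0,1]$ with
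\[
k_I\coloneqq\int_I\kappa_{4r}(t,Y_t)\di t\le\delta .
\]
They have length at least $e^{-CN}$. For $t$ in a step $I$, we set $A_r(t,Y_t)\coloneqq\fint_I\nabla b^r(t',Y_{t'})\di t'$.

We use the norm $\|A\|=|A|+|A|_*$. Its dual unit ball consists of the sums $\Sigma_0+\Theta$ with $|\Sigma_0|\le1$ and $|\Theta|_{\rm op}\le1$. Put $V(r)=\iint\|A_r\|\lesssim\cK$.

\begin{lemma}\label{lem:time}
Let $r'\le\delta r$.
\begin{enumerate}
\item If $I$ is a step of an $r$-trajectory $Y$ and $\psi$ is supported in $B_r$, then
\[
\Big|\int_I\int\psi(x-Y_t)(\nabla b-A_{r'})\Big|\lesssim\delta r^{d+1}\Lip(\psi)k_I,\qquad\int_I\int_{B_r(Y_t)}|A_{r'}|\lesssim r^dk_I.
\]
\item There is a field $T_r$, independent of $r'$ and valued in the dual unit ball, such that $|\nabla T_r|\lesssim1/r$, the measure $\vartheta_r=|(\partial_t+b\cdot\nabla)T_r|$ has mass $\lesssim N^2\cK/\delta$, and
\begin{equation}\label{eq:V}
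0\le\iint\big(\|A_{r'}\|-T_r:A_{r'}\big)\le V(r')-V(r)+C\delta N\cK .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I'$ be a step of an $r'$-trajectory $Y'$ with $|Y'-Y|\le2r$ at some time of $I\cap I'$. As long as $|Y'-Y|\le3r$, we have
\[
|\dot Y'-\dot Y|\lesssim r\kappa_{4r'}(t,Y'),\qquad\kappa_{4r}(t,Y)\le\kappa_{4r'}(t,Y').
\]
The first bound follows from Poincar\'e's inequality on dyadic balls around $Y'$, and the second from an inclusion of balls. Thus $Y'-Y$ varies by $O(\delta r)$ on $I'$, and $I'\subset I$ by the maximality of $I$. On $I'$ the fields $A_{r'}$ and $\nabla b^{r'}$ have the same integral along $Y'$, while $\psi(Y'-Y)$ is constant up to $O(\delta r\Lip\psi)$. We integrate over $Y'$, using that the flow of $b^{r'}$ preserves measure. Replacing $\nabla b^{r'}$ by $\nabla b$ costs $O(r'r^d\Lip(\psi)k_I)$. This gives (i).

Let $T_r^0$ be a Borel function of $A_r$, valued in the dual ball, with $T_r^0:A_r=\|A_r\|$. Set $T_r=\varphi_r*T_r^0$. Since $T_r^0$ is constant on each step of each $r$-trajectory, (i) with $\psi=\varphi_r$ gives $\iint T_r:A_{r'}=V(r)+O(\delta N\cK)$. This is \eqref{eq:V}. In each dyadic generation at most $\delta^{-1}\int_0^1\kappa_{4r}(t,Y_t)\di t$ intervals are subdivided, so the jumps of $T_r^0$ contribute $O(N^2\cK/\delta)$ to $\vartheta_r$. The rest of $\vartheta_r$ has mass $\lesssim\iiint|\nabla\varphi_r(x-y)||b(x)-b^r(y)|\lesssim\cK$.
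\end{proof}

\section{Reduction to a Lipschitz front via a Hall condition}\label{sec:front}

We may assume $\alpha\ge1/2$. Choose $0<\eta<1/100$ with $\alpha(2-\frac1{3d}+\eta)<1$, and then $\gamma>0$ much smaller than $\eta$, depending on $d$. Put
\[
N=|\log|h||,\qquad K=2N^\alpha,\qquad L=\lfloor K^{2/(3d)}\rfloor,\qquad\ell=K^{-1-\eta}\sqrt L .
\]
For small $|h|$ we have
\begin{equation}\label{eq:par}
(L\ell)^{d'}\le K^{-1-\eta},\qquad L\le K^{2/9},\qquad\ell\le K^{-8/9},\qquad(K/\ell)\log K=o(N).
\end{equation}
We write $A\lap B$ for $A\le K^{C\gamma}B$ with $C=C(d)$. The number $K$ is always as large as needed.

Let $S(a)=X_1^{-1}(X_1(a)+h)$. This map preserves measure, and we call $Sa$ the \emph{partner} of $a$. We shall derive a contradiction from the following assumption:
\begin{equation}\label{HP}
\text{there is a compact set $P$ with $|P|>2\cK/K$ and $\dist(a,Sa)>|h|^{1/2}$ for all $a\in P$.}\tag{HP}
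\end{equation}
It implies $0<\cK\le K$, so Section~\ref{sec:qd} applies.

\subsection{Choice of a cylinder}

We work in a block of scales whose top is normalized to $16$. In these units we put
\[
r_j=\delta^{10j},\qquad s_j=\delta^5r_j,\qquad r_*=\delta^{10L+20},\qquad r_\flat=\delta r_* .
\]
We also put $\tilde\mu=|A_{r_\flat}|\di x\di t$ and, for $1\le j\le L$,
\[
T^j=T_{\delta^{-3}s_j},\qquad\lambda^j=\|A_{\delta s_j}\|-T^j:A_{\delta s_j},\qquad\tilde\lambda^j=\|A_{r_\flat}\|-T^j:A_{r_\flat}.
\]
Sums over $r$ run over the dyadic scales of the block.

\begin{lemma}\label{lem:cyl}
After a dilation and a time-dependent translation, there are times $t_0<t_1$ with the following properties. Write $\cC=[t_0,t_1]\times B_8$, and call \emph{intruders} the particles that lie outside $B_8$ at time $t_0$.
\begin{enumerate}
\item There is a measure $\nu\le\mu$ such that, for every Borel set $U\subset[t_0,t_1]\times B_5$,
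\begin{equation}\label{eq:Hall}
\mu(U)\le\nu(U)+2K\,\big|\{\text{intruders }a:|X_t(a)-x|<r_\flat\text{ for some }(t,x)\in U\}\big|.
\end{equation}
\item There are unit matrices $\Sigma(t)$ such that, with $\lambda^0=|\nabla b^{r_\flat}|-\Sigma(t):\nabla b^{r_\flat}$,
\[
\nu(\cC)+\int_\cC\Big(\lambda^0+\sum_r\lambda_r+\sum_{j=1}^L\lambda^j+\frac1L\sum_{j=1}^L\tilde\lambda^j\Big)\lap L\ell,\qquad\int_{t_0}^{t_1}\lambda_{16}(t,0)\di t\lap\ell .
\]
\item We have $\mu(\cC)+\tilde\mu(\cC)\lesssim K$, $\int_\cC\kappa_{r_\flat}\lesssim K^3$ and $\sum_j\vartheta_{\delta^{-3}s_j}(\cC)\lesssim K^6/\delta$.
\item The origin is a trajectory. A second trajectory is outside $B_{16}$ at time $t_0$ and inside $B_{r_\flat}$ at time $t_1$. Along both, $\sum_r\int_{t_0}^{t_1}D_r\di t\lap L\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n=\lceil K/(L\ell)\rceil$. By \eqref{eq:par}, there are dyadic scales $|h|^{1/2}>\rho_1>\dots>\rho_{n+1}>|h|$ with $\rho_{i+1}=\delta^{10L+30}\rho_i$, and we may shift all of them by any dyadic factor up to one period. By \eqref{eq:sum}, some shift gives $\sum_i\iint\lambda_{\rho_i}\lesssim\cK/L$.

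Call $a$ \emph{$i$-active} at time $t$ if $\dist(X_t(a),X_t(Sa))<\rho_i$. For a compact set $P'$, let $\cO_i(P')$ be the open set of all $(t,x)$ such that $\dist(x,X_t(a))<10\rho_i$ for some $a\in P'$ which is $i$-active at time $t$. Starting from $P_0=P$, let $P_i$ maximize
\[
K|P'|-\mu(\cO_i(P'))
\]
among the compact subsets $P'$ of $P_{i-1}$. A maximizer exists because this functional is upper semicontinuous for Hausdorff convergence. The sets $\cO_i=\cO_i(P_i)$ decrease with $i$ and the maxima do not decrease. Hence $K|P_{n+1}|\ge K|P|-\cK\ge\cK$. Let $\nu_i$ be the restriction of $\mu$ to $\cO_i\setminus\cO_{i+1}$, so that $\sum_i\nu_i\le\mu$.

Given $U\subset\cO_{i+1}$, remove from $P_{i+1}$ the relatively open set $P(U)$ of those $a$ for which $\cO_{i+1}(\{a\})$ meets $U$. Maximality gives
\begin{equation}\label{eq:max}
\mu(U)\le K|P(U)|.
\end{equation}

Choose $i\le n$ and $a_0\in P_{n+1}$ uniformly at random. For any densities $F_i\ge0$, the expectation of $\int_0^1\fint_{B_{\rho_i}(X_t(a_0))}F_i$ is at most $\frac K{n\cK}\sum_i\iint F_i$. The same bound holds for the integrals along $X_t(a_0)$ and $X_t(Sa_0)$. We apply this to the densities in (ii)--(iv), formed in the block with top $\rho_i$. Their sums over $i$ are controlled by \eqref{eq:sum}, by \eqref{eq:Dr} and by Lemma~\ref{lem:time}. When we telescope \eqref{eq:V}, the same inequality controls $V$ across the gaps between the ranges of scales. For $\lambda^0$, we let $\Sigma(t)$ be the direction of $\varphi_{\rho_i}*\nabla b^{r_\flat}$ at $X_t(a_0)$ and telescope as in \eqref{eq:sum}. Thus some pair $(i,a_0)$ satisfies all the bounds. We move $X_t(a_0)$ to the origin and rescale so that $\rho_i=16$.

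Let $t_1$ be the first time at which $Sa_0$ is at distance $\rho_{i+1}$ from the origin. Let $t_0$ be the last earlier time at which $B_{16}$ contains no $i$-active particle of $P_i$. Then (iv) holds, and $(t_0,t_1]\times B_8\subset\cO_i$. No $a\in P_i$ lies in $B_8$ together with its partner at time $t_0$. So for each $a\in P(U)$ either $a$ or $Sa$ is an intruder, and both come within $11\rho_{i+1}<r_\flat$ of $U$. Now \eqref{eq:max} gives (i) with $\nu=\nu_i$.
\end{proof}

From now on particles are labeled by their positions at time $t_0$.

\subsection{Rigid cones}

\begin{proposition}\label{prop:cone}
There are constants $\beta,c_*>0$ depending on $d$, a unit vector $\ax$, a compact set $Z_0\subset B_{\beta^2}(\ax)$ with $|Z_0|\gtrsim1$, and a continuous function $\tau:Z_0\to(t_0,t_1]$ with the following properties. Write $\Gamma_r(x)=B_{\beta r}(x-r\ax)$. For $a\in Z_0$ and $Kr_*\le r\le1$, the trajectory $X_t=X_t(a)$ stays in $B_2$ until $\tau(a)$, and
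\begin{gather}
\int_{t_0}^{\tau(a)}\fint_{B_{4r_*}(X_t)}|\nabla b|=c_*,\label{eq:tip}\\
\int_{t_0}^{\tau(a)}\Big(\fint_{5\Gamma_r(X_t)}|\nabla b|+\frac1r\Big|\dot X_t-\fint_{\Gamma_r(X_t)}b\Big|\Big)\di t\lap K^{-\eta}.\label{eq:cone}
\end{gather}
Let $\cL_r(a)$ be the set of particles that visit $6\Gamma_r(X_t)$ during $[t_0,\tau(a)]$ and whose position relative to $X_t$ oscillates by more than $\beta r/10$ in that interval. With $\hat r\in[40\beta r,80\beta r)$ dyadic,
\begin{equation}\label{eq:leak}
|\cL_r(a)|\lap K^{-1-\eta}r^d\omega_r(a),\qquad\text{where }\ \omega_r(a)\coloneqq\frac1{L\ell}\int_{t_0}^{\tau(a)}\fint_{B_{2r}(X_t)}\lambda_{\hat r}\lap1 .
\end{equation}
Finally, along $X_t$ on $[t_0,\tau(a)]$ we have $\int\kappa_{r_\flat}\le K^4$, and each $T^j$ has total variation at most $K^7/\delta$.
\end{proposition}

\begin{proof}
Fix constants $1\gg c_0\gg c_1\gg\beta\gg c_*$, and put $v=b^{r_\flat}$. In \eqref{eq:Dr} and Lemma~\ref{lem:escape} we may replace $b^{r/Q}$ by $v$, at the price of slightly larger balls and an error $CQ^{-1}\fint|\nabla b|$.

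\emph{Step 1: the axis.} Let $t_*$ be the first time at which $\int_{t_0}^{t_*}\int_{B_{c_0}}|\nabla v|=m_0\coloneqq K^{-\eta}/L$. This happens before $t_1$. Otherwise \eqref{eq:Dr}, with $r$ comparable to $c_0$, would prevent the second trajectory of Lemma~\ref{lem:cyl}(iv) from reaching $B_{r_\flat}$. Choose a coordinate vector $\ax$ such that the times with $|\Sigma(t)\ax|\ge d^{-1/2}$ contribute at least $m_0/d$ to this integral. Write $z^\perp$ for the component of $z$ orthogonal to $\ax$.

Call $t$ \emph{steep} if $|\Sigma(t)\ax|\le c_1$. At such a time pick a unit vector $n$ with $|\Sigma n|\ge d^{-1/2}$. Lemma~\ref{lem:dir}(i) applies with $P_\pm=B_\beta(\pm c_0n/2)$ and with $U$ any ball of radius $60\beta$ centered on $[-2\ax,2\ax]$. So the integral of $|\nabla v|$ over the column $\{|z\cdot\ax|\le2,\ |z^\perp|\le30\beta\}$ is $\lesssim\int_{B_{c_0}}|\nabla v|+\int_{B_8}\lambda^0$. Consequently the density
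\[
F\coloneqq\lambda^0+\nu+Q^{-1}|\nabla b|+\mathbf 1_{\rm steep}\mathbf 1_{\rm column}|\nabla v|
\]
has mass $\lesssim m_0$ in $[t_0,t_*]\times B_8$.

There are $O(L\log K)$ dyadic scales. By Chebyshev's inequality, all particles of $B_{\beta^2}(\pm\ax)$ outside a set of measure $K^{-\gamma}$ are \emph{good} in the following sense. Over the times $t\le t_*$ with $X_t\in B_2$ they satisfy
\[
\sum_{r\le2}\int\fint_{B_{2r}(X_t)}F\lap K^{-\eta},\qquad\int D_{r_*}(t,X_t)\lap L\ell,\qquad\sup_r\omega_r\lap1,
\]
as well as the last two bounds of the statement.

\emph{Step 2: a continuity argument.} Let $a\in B_{\beta^2}(\ax)$ be good. Let $\tau(a)$ be the smaller of $t_*$ and the first time at which the integral in \eqref{eq:tip} reaches $c_*$. Suppose that, on some interval $[t_0,t']$ with $t'\le\tau(a)$,
\begin{equation}\label{eq:boot}
|X_t-a|\le\beta^2,\qquad\int_{t_0}^{t'}\fint_{\Gamma_r(X_t)}|\nabla v|\le c_*\quad\text{for }r_*\le r\le1+c_0/4 .
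\end{equation}
We claim that the same integrals over $20\Gamma_r$ are $\lesssim c_*$, with a constant independent of $c_*$. For $r\le2r_*$ this follows from the definition of $\tau$. For $r\ge1-c_0/4$ the ball lies in $B_{c_0}$. For the other $r$, the steep times are controlled by $F$. At the remaining times we apply Lemma~\ref{lem:dir}(i) with $U=20\Gamma_r$ and with $P_\pm$ of radius $\beta r/2$, centered at $X_t-r\ax\pm50\beta r\ax/c_1$. The convex hull of $P_\pm$ is covered by boundedly many of the balls in \eqref{eq:boot}, and the claim follows.

Now use \eqref{eq:Dr} at scale $r_*$ and telescope the means of $v$ along the balls $\Gamma_r$. This gives $\int|\dot X_t-\fint_{16\Gamma_r}v|\di t\lesssim c_*r$. With $r=1$, and \eqref{eq:Dr} at the origin, we get $|X_t-a|\lesssim c_*$. Moreover Lemma~\ref{lem:escape} applies with $\xi=X_t-r\ax$, with $\rho=4\beta r$, at scale $\hat r$, and with $x(t)-\xi(t)$ any constant vector in $B_\rho$. Choosing the best vector gives \eqref{eq:leak} on $[t_0,t']$. Every intruder that visits $6\Gamma_r$ belongs to $\cL_r(a)$, so \eqref{eq:Hall} gives
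\[
\int_{t_0}^{t'}\fint_{5\Gamma_r}|\nabla b|\lap K^{-\eta}.
\]
Both bounds in \eqref{eq:boot} have improved, so they hold up to $\tau(a)$. Telescoping once more gives \eqref{eq:cone}. The same argument applies to the good particles near $-\ax$, with $-\ax$ in place of $\ax$.

\emph{Step 3: one side is reached.} For $1/2\le r\le1$ we may use $\lambda_{16}(t,0)$ in Lemma~\ref{lem:escape}. The last displayed integral is then $\lap K\ell^{d'}+L\ell=o(m_0)$. Suppose that on each side some good particle fails \eqref{eq:tip}, so that its time $\tau$ equals $t_*$. Boundedly many of their balls cover $\{|z\cdot\ax|\le1/3,\ |z^\perp|\le\beta/4\}$. At the times with $|\Sigma(t)\ax|\ge d^{-1/2}$, apply Lemma~\ref{lem:dir}(i) with $U=B_{c_0}$ and $P_\pm=B_{\beta/4}(\pm\ax/4)$. We obtain $m_0/d=o(m_0)$, which is absurd. So \eqref{eq:tip} holds for all good particles on one side, which we call $\ax$. Lusin's theorem provides $Z_0$.
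\end{proof}

We call the particles of $Z_0$ \emph{markers}, and say that $a$ \emph{lives} until $\tau(a)$. The \emph{latest} marker of a set is one that maximizes $\tau$. For dyadic $K^2r_*\le r\le1$ define the \emph{wall}
\[
\cW_r=\{(t,z):z\in3\Gamma_{r'}(X_t(a))\text{ for some }a\in Z_0,\ t_0\le t\le\tau(a),\ r/2\le r'\le r\},\qquad\cW=\bigcup_r\cW_r .
\]

\begin{lemma}\label{lem:wall}
\begin{enumerate}
\item Until one of two markers $a,a'$ dies, $X_t(a)-X_t(a')$ has total variation $\lap K^{-\eta}\max\{|a-a'|,Kr_*\}$.
\item We have $\sum_r\mu(\cW_r)\lap K^{-\eta}$. The intruders that enter $\cW$ have measure $\lap K^{-1-\eta}$.
\item Let $Z'\subset Z_0$ and $\tau'\le\tau$, and let $U^r=\{(t,z):t_0<t<\tau'(a),\ |z-X_t(a)|<r\text{ for some }a\in Z'\}$. Then $\tilde\mu(U^r)\lesssim\mu(U^{5r})+\delta$ for $K^2r_*\le r\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $r$ be the maximum in question. While the two markers are within $2r$ of each other, the ball $\Gamma_{r/\beta}$ of one lies in the ball $5\Gamma_{r/\beta}$ of the other. Now use \eqref{eq:cone} and Poincar\'e's inequality.

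For (ii), cover the labels by a grid of closed cubes of diameter $\beta r/10$, and take the latest marker of each cube. By (i), their balls $5\Gamma_{r'}$, for boundedly many $r'$, cover $\cW_r$. Also by (i), their balls $B_{2r}(X_t)$ have bounded overlap while they live. Summing \eqref{eq:leak} over these markers and over $r$ gives $\lap K^{-1-\eta}$, by Lemma~\ref{lem:cyl}(ii). We conclude with \eqref{eq:Hall}, since $L^2\ell\le K^{-4/9}$.

For (iii), a similar covering reduces the claim to a single marker and a tube of radius $3r$, with an error $\delta r^d$. Suppose that an $r_\flat$-trajectory meets this tube during one of its steps. By \eqref{eq:cone} and the proof of Lemma~\ref{lem:time}, it stays within $4r$ of the marker on the part of that step lying in $[t_0,\tau']$. Steps contained in $[t_0,\tau']$ are therefore controlled by $\mu$ on the tube of radius $5r$. Those containing $t_0$ or $\tau'$ contribute $O(\delta r^d)$.
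\end{proof}

\subsection{Choice of the scale}

For compact $Z\subset Z_0$ let $\Omega_j(Z)$ be the set $U^{r_j}$ above, with $Z'=Z$ and $\tau'=\tau$. Define
\[
\Phi_j\coloneqq\sup_Z\frac{|Z|^{\log K}}{1+\tilde\mu(\Omega_j(Z))}.
\]
Then $K^{-C}\le\Phi_1\le\dots\le\Phi_{L+1}\le1$. By Lemmas~\ref{lem:cyl} and~\ref{lem:wall}, we can fix $j\le L$ such that
\begin{equation}\label{eq:j}
\Phi_{j+1}\le\Big(1+\frac{C\log K}L\Big)\Phi_j,\qquad\int_\cC\lambda^j\lap\ell,\qquad\sum_{r_{j+1}\le r\le r_j}\mu(\cW_r)\le\frac1L .
\end{equation}
Fix $Z$ attaining $\Phi_j$ up to a factor $1+1/L$, and put $M=1+\tilde\mu(\Omega_j(Z))$. Then $|Z|\gtrsim1$ and $1\le M\lesssim K$. Using $Z$ as a competitor for $\Phi_{j+1}$, we find
\begin{equation}\label{eq:hug}
\tilde\mu\big(\Omega_j(Z)\setminus\Omega_{j+1}(Z)\big)\lap M/L .
\end{equation}

\begin{proposition}\label{prop:key}
There is a compact set $Z'\subset Z$ with $|Z\setminus Z'|\lesssim K^{-\gamma}$ and $1+\tilde\mu(\Omega_{j+1}(Z'))\le M/2$.
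\end{proposition}

This gives $\Phi_{j+1}\ge(2-o(1))\Phi_j$ and contradicts \eqref{eq:j}. So \eqref{HP} is refuted once the proposition is proved.

\section{Improved estimates via anisotropic Sobolev inequalities}

In this section markers are the elements of $Z$. A first attempt at Proposition~\ref{prop:key} is to treat $b$ as a shear of strength $M$ with defect $\ell$. The normal velocity then has normal derivative of size $\sqrt{M\ell}$, and a volume $M\ell$ of particles can reach the markers. This is larger than $M/K$, so \eqref{eq:Hall} gives nothing. The missing factor $L^{-1/2}$ comes from \eqref{eq:hug}. The normal velocity cannot jump across the front, so only the strain away from the front contributes to its gradient. To use this we first cut space-time into cells in which the front hardly moves.

\subsection{Cells and steps}\label{subsec:cells}

Put
\[
s=s_j,\qquad s'=s/Q,\qquad s''=s/Q^2,\qquad\Lambda=K^{10}s,\qquad R=Q^{d+5}s,
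\]
so that $\delta=(s''/R)^{2d+4}$. Let $C_*=10^4/\beta$ and $\fB=\{|z^\perp|<200R,\ |z\cdot\ax|<C_*R\}$. An error is \emph{negligible} if its sum over all the cells defined below is at most $K^{-10}$.

Divide the labels into cubes $\cQ$ of diameter $R$, refining a grid of large cubes of diameter $\delta^{-2}s$. Let $a_\cQ$ be the latest marker of $\cQ$. The \emph{neighbors} of $\cQ$ are the markers in those grid cubes of diameter $R/Q$ which meet $a_\cQ+2\fB$. We cut $[t_0,\tau(a_\cQ)]$ at $t_0$ and at the following times:
\begin{itemize}
\item whenever $\int\kappa_R(t,X_t(a_\cQ))\di t$ has grown by $Q^{-d-1}$;
\item whenever one of these small cubes loses its last marker;
\item whenever $T^j$ has varied by $1/Q$ along the latest marker of the large cube containing $\cQ$.
\end{itemize}
There are at most $Q^{d+2}$ cuts of the first two kinds. There are $O(QK^7/\delta)$ cuts of the third kind, and they depend only on the large cube. A \emph{cell} is a cube $\cQ$ together with one of the resulting intervals $J=(t',t'']$. The \emph{last cell} of a marker $a\in\cQ$ is the one with $\tau(a)\in J$.

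In a cell we measure positions from the $2C_*R$-trajectory $Y$ with $Y_{t'}=X_{t'}(a_\cQ)$. By \eqref{eq:cone} at scale $R/Q$ and the first kind of cut, the living neighbors move by $O(R/Q)$ in this frame. By Lemma~\ref{lem:wall}(i), the sets $\{(t,Y_t+z):t\in J,\ |z|\le 8C_*R\}$ have bounded overlap. On each of them $T^j=T+O(1/Q)$, for a constant $T=\Sigma_0+\Theta$ in the dual ball.

The steps $I$ of the cell are the steps of $Y$, intersected with $J$. We have $\sum R^dk_I\lesssim K^4$, the sum being over all steps of all cells. Define
\[
u_I(z)=\int_I\big(b^{s''}(t,Y_t+z)-\dot Y_t\big)\di t,\qquad g_I=|\nabla u_I|,\qquad\lambda_I=\|\nabla u_I\|-T:\nabla u_I .
\]
A bar denotes convolution with $\varphi_{s'}$. Let $\Sigma$ be the direction of $\Sigma_0$, chosen arbitrarily if $\Sigma_0=0$. Both $(u_I,g_I,\lambda_I)$ and $(\bar u_I,\bar g_I,\bar\lambda_I)$ satisfy \eqref{eq:dir}. On $\fB$ we have $|u_I|/R+g_I\lesssim(R/s'')^dk_I$. Together with \eqref{eq:cone}, the same crude bound shows that a marker moves by $o(s'')$ during a step. When speaking of a step, we take positions at its start, and call a marker living if $\tau(a)>\inf I$.

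\subsubsection*{Particles follow $\bar u_I$}
For the particle at $z\in\fB$ let
\[
{\rm err}_I(z)=\frac1s\int_I|b-\varphi_{s'}*b^{s''}|(t,X_t)\mathbf 1_{\{|X_t-Y_t|<2C_*R\}}\di t+\frac{k_I}Q.
\]
If ${\rm err}_I(z)\le1$, the bounds above show that the particle stays within $s\,{\rm err}_I(z)+s''$ of $z$ during the step, and that its displacement is $\bar u_I(z)+O(s\,{\rm err}_I(z))$. The integrals $\int_\fB{\rm err}_I$ sum to $O(K^4/Q)$, so they are negligible.

\subsubsection*{Exceptional particles}
A marker $a$ is \emph{sheltered} at time $t$ if its label lies in $\Gamma_r(a')$ for some $r\ge\Lambda/\beta$ and some marker $a'$ with $\tau(a')\ge t$. By Lemma~\ref{lem:wall}(i), the ball of radius $\Lambda$ around $a$ then lies in $\cW$ up to time $\min\{t,\tau(a)\}$. A marker with $\tau(a)\ge t$ that is not sheltered is \emph{exposed}. In a column of labels of diameter $\Lambda$ parallel to $\ax$, the heights of exposed markers differ by at most $\Lambda/\beta$. Hence, at any given time, the particles within $\Lambda$ of the exposed markers of a label cube of size $\rho\ge\Lambda$ have measure $\lesssim\Lambda\rho^{d-1}$.

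Let $\cN$ consist of the following particles:
\begin{itemize}
\item those within $\Lambda$ of an exposed neighbor of some $\cQ$ at a cut time of $\cQ$;
\item those with $\int_{t_0}^{t_1}|b-\varphi_{s'}*b^{s''}|(t,X_t)\mathbf 1_{B_8}(X_t)\di t\ge K^{-10}s$;
\item the intruders that enter $\cW$.
\end{itemize}
The first set has measure $\lesssim Q^{d+2}\Lambda/R+QK^7\delta\Lambda/s$, and the second has measure $\lesssim K^{11}/Q$. Thus $|\cN|\lap K^{-1-\eta}$. Intruders outside $\cN$ are called \emph{ordinary}. We shall choose $Z'\subset Z\setminus\cN$. Each marker of $Z'$ is then sheltered at the start of its last cell, and no ordinary intruder has come within $\Lambda$ of it by that time.

A cell is \emph{trivial} if $\sum_Ik_I\le\delta^{1/2}$, or if some neighbor with $\tau>t'$ has label at height at least $C_*R/2$ above $a_\cQ$. In the first case ordinary intruders and markers move by less than $s$. In the second case the markers of $\cQ$ stay sheltered. So no ordinary intruder ever comes within $s$ of a marker of $Z'$ whose last cell is trivial.

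Suppose that we choose times $\tau'\le\tau$ on $Z'$. Let $\mathfrak m$ be the measure of the ordinary intruders that come within $2s''$ of some $a\in Z'$ before $\tau'(a)$. By \eqref{eq:Hall} and Lemma~\ref{lem:wall}(iii), the corresponding tube $U=U^{r_{j+1}}$ satisfies
\begin{equation}\label{eq:principle}
\mu(U)+\tilde\mu(U)\lesssim K\mathfrak m+K^{-\eta/2}.
\end{equation}

\subsubsection*{The front}
Consider a nontrivial cell and a step $I$. The union of the cones $\bigcup_{r>0}\Gamma_r(x)$, over the positions $x$ of the living neighbors, is the region below a Lipschitz graph $G_I$. Inside $\fB$ this graph stays in $\{|z\cdot\ax|\le0.6\,C_*R\}$. By the second kind of cut, all the graphs of the cell are within $O(R/Q)$ of each other.

Remove from $\fB$ a layer of vertical thickness $Cs''$ around $G_I$, with $C$ large. Let $O_I$ and $W_I$ be the remaining parts above and below it. Let $F_I\supset O_I$ be the set of points of $\fB$ at distance at least $3s''$ from all living markers. Put
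\[
w_I=\int_\fB g_I,\qquad\sigma_I=\int_{F_I\cup W_I}g_I .
\]

\begin{lemma}\label{lem:sums}
Summing over the steps of the nontrivial cells, we have
\begin{equation}\label{eq:sums}
\sum w_I\lesssim M,\qquad\sum\sigma_I\lap M/L,\qquad\sum\int_\fB\lambda_I\lap\ell .
\end{equation}
Moreover, up to errors whose integrals over $\fB$ sum to at most $K^{-1/3}$,
\begin{equation}\label{eq:reverse}
\int_I(\varphi_{s''}*|A_{r_\flat}|)(t,Y_t+z)\di t\lesssim g_I(z).
\end{equation}
\end{lemma}

\begin{proof}
For $r=r_\flat$ and for $r=\delta s$, Lemma~\ref{lem:time}(i) gives
\[
\nabla u_I(z)=\int_I(\varphi_{s''}*A_r)(t,Y_t+z)\di t+O\big(\delta(R/s'')^{d+1}k_I\big)
\]
on complete steps. On the first and last steps both sides are $\lesssim(R/s'')^d\delta\le(R/s'')^d\delta^{1/2}\sum_Ik_I$. All these errors are negligible, and so is the effect of replacing $T^j$ by $T$.

The first and third bounds in \eqref{eq:sums} now follow from convexity and \eqref{eq:j}. The contribution of $F_I$ to the second is controlled by \eqref{eq:hug}. For $W_I$ we use
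\begin{equation}\label{eq:gmu}
g_I(z)\le\int_I(\varphi_{s''}*|\nabla b|)(t,Y_t+z)\di t .
\end{equation}
Throughout the step, the $s''$-neighborhood of $W_I$ lies in the walls $\cW_r$ with $r_{j+1}\le r\le r_j$, unless a label cube of diameter $s''$ loses its last neighbor during that step. Each $\cQ$ has $O((R/s'')^d)$ such steps, each with $w_I\lesssim\delta R^d$, and this is negligible. So \eqref{eq:j} applies.

For \eqref{eq:reverse}, write $|A_{r_\flat}|\le T^j:A_{r_\flat}+\tilde\lambda^j$, and recall that $\int_\cC\tilde\lambda^j\lap L^2\ell\le K^{-4/9}$.
\end{proof}

\subsection{The velocity near the front}

Put $\theta=\sqrt{\ell/M}$, so that $K^{-2}\le\theta\le K^{-4/9}$. For a nontrivial cell let $w=\sum_Iw_I$, $\sigma=\sum_I\sigma_I$ and $g=\sum_Ig_I$. Call the cell \emph{regular} if
\begin{equation}\label{eq:regular}
0<w\le K^\gamma\int_{B_{3R}}g,\qquad\sigma\lap w/L,\qquad\sum_I\int_\fB\lambda_I\lap\theta^2w .
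\end{equation}
By \eqref{eq:sums}, we can fix the implicit exponents so that the integrals $\int_{B_{3R}}g$ of the other nontrivial cells sum to $O(K^{-\gamma}M)$.

\begin{lemma}\label{lem:structure}
In a regular cell there are a set $\cS\subset B_{6R}$ and an orthonormal basis $e_1,\dots,e_d$ with $1\lap e_d\cdot\ax$ such that
\[
\int_{B_{3R}\setminus\cS}g\lesssim K^{-\gamma}w,\qquad\sum_I\int_{\{\dist(\cdot,\cS)<\theta R\}}E_I\lap w .
\]
Here, with $\bar u=\bar u_I$ and $\bar g=\bar g_I$,
\[
E_I\coloneqq\bar g+\frac{|\nabla\bar u-\bar g\,e_1\otimes e_d|}\theta+\frac{\sqrt L}\theta\big(|\partial_1\bar u_1|+|\partial_d\bar u_d|\big)+\frac1{\theta^2}\sum_{i\ne1,\ k\ne d}|\partial_k\bar u_i| .
\]
\end{lemma}

\begin{proof}
Rescale so that $R=1$, and let $u=\sum_Iu_I$. This field satisfies \eqref{eq:dir} with $g$ and $\sum_I\lambda_I$.

\emph{Step 1: $\Sigma$ is close to a shear.} Choose $\psi\in C^1_c(\fB)$ with $|\nabla\psi|\lesssim1$ and $\partial_\ax\psi\ge\mathbf 1_{\{|z^\perp|\le3\}}$ on $\{|z\cdot\ax|\le0.7\,C_*\}$. Then $\int g\,\partial_\ax\psi\ge K^{-\gamma}w-C\sigma\gtrsim K^{-\gamma}w$. Lemma~\ref{lem:dir}(iii) gives orthogonal unit vectors $m,n$ with $n\cdot\ax\gtrsim K^{-\gamma}$ and $|\Sigma-m\otimes n|\lap\theta$. Thus, with $\lambda_I'=\lambda_I+K^{C\gamma}\theta^2g_I$,
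\begin{equation}\label{eq:shear}
|\nabla u_I-g_I\,m\otimes n|^2\lesssim g_I\lambda_I',\qquad\sum_I\int_\fB\lambda'_I\lap\theta^2w .
\end{equation}
Fix $H=K^{C\gamma}\theta\ge2\theta$ such that $\sum_I\int_\fB|\nabla u_I-g_I\,m\otimes n|\le K^{-\gamma}Hw$.

\emph{Step 2: the strain lies in few slabs.} Let
\[
S_k=\{|z\cdot n-kH|\le H,\ |z-(z\cdot n)n|\le4\},\qquad|kH|\le4.
\]
Call $S_k$ \emph{heavy} if $\int_{3S_k}g\ge K^{-\gamma}w$, and let $\cS$ be the union of the heavy slabs. There are $O(K^\gamma)$ of them.

Compare $g$ with $\partial_n(m\cdot u)$. We see that bounded translations orthogonal to $n$ change $g^H=\varphi_H*g$ by $O(K^{-\gamma}w)$ in $L^1(B_{20})$. So on $B_4$, up to this error, $g^H$ agrees with its average over the discs of radius $5$ orthogonal to $n$ and centered on $\mathbb Rn$. Within distance $H$ of a slab that is not heavy, this average is $\lesssim K^{-\gamma}w/H$. On the other hand, apart from mass $\sigma$, the function $g^H$ is concentrated within $O(H)$ of the graphs, and this is a set of volume $O(H)$. Hence $\int_{B_3\setminus\cS}g\lesssim K^{-\gamma}w$. If $\cS$ is empty we are done.

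\emph{Step 3: the normal velocity does not jump.} Let $c_I^+$ and $c_I^-$ be the means of $u_I$ on $O_I$ and $W_I$, and let $J_I=c_I^+-c_I^-$. Write
\[
u_I=c_I^-+J_I\mathbf 1_{O_I}+f_I+f_I',\qquad f_I=(u_I-c_I^+)\mathbf 1_{O_I}+(u_I-c_I^-)\mathbf 1_{W_I},
\]
where $f'_I$ is supported in the removed layer. The Poincar\'e and trace inequalities on these uniformly Lipschitz domains give, for every vector $q$,
\[
|J_I|\lesssim w_I,\qquad\|f_I'\|_{L^1}\lesssim s''w_I,\qquad\|q\cdot f_I\|_{BV(\fB)}\lesssim\int_{O_I\cup W_I}|\nabla(q\cdot u_I)| .
\]
In particular $\|f_I\|_{BV}\lesssim\sigma_I$. By \eqref{eq:regular}, \eqref{eq:shear} and the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:normal}
\sum_I\|q\cdot f_I\|_{BV}\lap\theta w/\sqrt L\qquad\text{whenever }|q-n|\lap\theta .
\end{equation}
We also use that the integral of a $BV$ function over $6S_k$ is $\lesssim H$ times its norm.

Let $\chi_k$ be a cutoff between $3S_k$ and $6S_k$, with $|\partial_n\chi_k|\lesssim1/H$ and with bounded derivatives along $n^\perp$. Fix one heavy $k$. Let $O$ be the set $O_I$ of the first step, and put $\mathbf n=\int_O\nabla\chi_k$. The component of $\mathbf n$ along $n^\perp$ is $O(H)$. Since $|O_I\triangle O|\lesssim1/Q$,
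\[
K^{-\gamma}w\lesssim\int\chi_k\,\partial_n(m\cdot u)=-(n\cdot\mathbf n)\sum_Im\cdot J_I+O\Big(\sigma+\frac w{QH}\Big).
\]
Thus $|n\cdot\mathbf n|\gtrsim K^{-\gamma}$. With the appropriate sign, $e_d=\pm\mathbf n/|\mathbf n|$ satisfies $|e_d-n|\lap\theta$. In each step, incompressibility gives $\int\nabla\chi_k\cdot u_I=0$, and so
\[
|J_I\cdot\mathbf n|\lesssim\|n\cdot f_I\|_{BV}+H\sigma_I+\frac{w_I}{QH}.
\]
Together with \eqref{eq:normal} and $s''/s'=1/Q$, this yields
\begin{equation}\label{eq:ud}
\sum_I\int_{B_{100}}|\nabla(e_d\cdot\bar u_I)|\lesssim\sum_I\Big(|e_d\cdot J_I|+\|e_d\cdot f_I\|_{BV}+\frac{w_I}Q\Big)\lap\frac{\theta w}{\sqrt L}.
\end{equation}

\emph{Step 4: the transversal block.} Let $\Pi_m$ and $\Pi_n$ be the projections onto $m^\perp$ and $n^\perp$. For $A=\nabla u_I$ put $A_0=m\cdot An$ and $A'=\Pi_mA\Pi_n$. Passing to diagonal blocks decreases the nuclear norm, so $|A|_*\ge|A_0|+|A'|_*$. Let $\zeta=1-m\cdot\Theta n\in[0,2]$. Since $|\Theta|_{\rm op}\le1$, the vectors $\Pi_m\Theta n$ and $\Pi_n\Theta^Tm$ have length at most $\sqrt{2\zeta}$. By \eqref{eq:shear},
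\[
\lambda_I\ge|A|_*-\Theta:A\ge|A'|_*-\Theta:A'+\zeta g_I-C\sqrt{\zeta g_I\lambda_I'},
\]
and therefore $|A'|\le\Theta:A'+C\lambda_I'$. The term $\Theta:A'$ involves only derivatives of $\Pi_mu_I$ along $n^\perp$. Subtracting the mean and integrating by parts, we get
\[
\int\chi_k\,\Theta:A'\lesssim H\int_\fB|\nabla(\Pi_mu_I)|.
\]
Summing over $I$ and over the heavy $k$ gives $\sum\int\chi_k|A'|\lap\theta^2w$.

Finally, choose a unit vector $e_1\perp e_d$ with $|e_1-m|\lap\theta$. In the new basis the transversal block is $\lap|A'|+\theta|A-g_I\,m\otimes n|+\theta^2g_I$, so it obeys the same bound. The estimate for $\partial_d\bar u_d$ is \eqref{eq:ud}. The estimate for $\partial_1\bar u_1$ then follows from $\operatorname{div}\bar u=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}

We distinguish three ranges of $M$. In each of them we remove $\cN$ from $Z$, remove a further set of measure $O(K^{-\gamma})$ by Chebyshev's inequality where needed, and pass to a compact subset $Z'$. We write $x_I$ for the position of a marker at step $I$. Sums along a marker run over the steps of its last cell in which it is living.

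\subsubsection*{Case 1: $M\le L^{3/4}$}
Here $M\le K^{1/6}$. Consider a marker whose last cell is nontrivial.

Suppose first that, in this cell, $|\Sigma-m\otimes n|\le K^{-7/20}$ for some orthogonal unit vectors $m,n$. Let $\mathcal T=\{|z\cdot m|\le Ds,\ |\Pi_mz|\le s\}$, with $D$ to be chosen. By \eqref{eq:sums} and measure preservation, we may assume
\begin{equation}\label{eq:needle}
\sum_I\fint_{x_I+6\mathcal T}\bar g_I\lap M,\qquad\sum_I\Big(\fint_{x_I+6\mathcal T}\bar\lambda_I+\frac1s\mathcal I_s\bar\lambda_I(x_I)\Big)\lap\ell .
\end{equation}
The implicit exponents do not depend on $D$. We take $D=K^{C\gamma}M$ with a larger $C$. The numbers $p_I=s^{-d}\int_{x_I+6\mathcal T}|\nabla\bar u_I-\bar g_I\,m\otimes n|$ satisfy
\[
\sum_Ip_I\lap M\big(K^{-7/20}M+\sqrt{M\ell}\big)\lesssim K^{-1/60}.
\]
Let $\mathsf g_I$ be the largest mean of $\bar g_I$ on a ball of radius $s$ centered in $x_I+\mathcal T$. Test $\partial_n(m\cdot\bar u_I)$ against a normalized bump of size $s$, and slide the bump along $m$. The result varies by $O(p_I)$, and it differs by $O(p_I)$ from the corresponding mean of $\bar g_I$. Hence $\sum_I\mathsf g_I\lap M$.

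Apply Lemma~\ref{lem:dir}(ii) to $\Pi_m\bar u_I$ with parameter $D$, and to $m\cdot\bar u_I$ with parameter $1$. For $z\in x_I+\mathcal T$, the difference $v=\bar u_I(z)-\bar u_I(x_I)$ satisfies
\[
|\Pi_mv|+\frac{|m\cdot v|}D\lesssim s\Big(\frac{\mathsf g_I}D+p_I\Big)+D\,\mathcal I_s\bar\lambda_I(x_I)+D\,\mathcal I_s\bar\lambda_I(z).
\]
All terms on the right except the last sum to $o(s)$. An ordinary intruder starts the cell outside $x_I+\mathcal T$. If it comes within $s/2$ of the marker, it therefore has $\sum_I\mathcal I_s\bar\lambda_I\gtrsim s/D$ along the part of its path in $x_I+\mathcal T$. By the $L^{d',\infty}$ bound and \eqref{eq:needle}, these intruders have measure
\begin{equation}\label{eq:light}
\lap s^d(M^2\ell)^{d'}.
\end{equation}

Suppose now that there are no such $m,n$. Then either $|\Tr\Sigma|$ or the distance of $\Sigma$ from the rank-one matrices is $\gtrsim K^{-7/20}$. We may assume \eqref{eq:needle} with $B_{10s/\beta}$ in place of $6\mathcal T$. Apply Lemma~\ref{lem:dir}(iii), with $\partial_\ax\psi$ the difference between a bump on $B_{3s}(x_I)$ and its translate inside $\Gamma_{4s/\beta}(x_I)$. The second bump is controlled by \eqref{eq:cone} and \eqref{eq:gmu}. In both cases we obtain
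\[
\sum_I\fint_{B_{2s}(x_I)}\bar g_I\lap K^{-\eta}+K^{7/20}\sqrt{M\ell}\le K^{-\eta}+K^{-1/90}.
\]
So Lemma~\ref{lem:dir}(ii), with $D=1$ on the ball $B_s(x_I)$, gives \eqref{eq:light} again.

Take the latest marker of $Z'$ in each label cube of diameter $s/10$. By Lemma~\ref{lem:wall}(i), the other markers of the cube stay within $s/4$ of it. With $\tau'=\tau$, we deduce from \eqref{eq:par} that
\[
K\mathfrak m\lap K(M^2\ell)^{d'}\le K^{-\eta}M^{2d'}L^{-d'}\le K^{-\eta}M .
\]
The last inequality holds because $\frac34(2d'-1)\le d'$ for $d\ge3$. By \eqref{eq:principle}, both $\mu$ and $\tilde\mu$ give $\Omega_{j+1}(Z')$ mass $\lesssim K^{-\eta/2}M$. On the other hand, integrating \eqref{eq:tip} over $Z'$ gives $\mu(\Omega_{j+1}(Z'))\gtrsim1$. Hence $M\gtrsim K^{\eta/2}$, and the proposition follows in this case.

\subsubsection*{Case 2: $L^{3/4}<M\le K^{-\eta/2}/\ell$}
Here $\theta M\le K^{-\eta/4}$. In a regular cell we use the basis of Lemma~\ref{lem:structure} and the norm
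\[
|z|_\square=s^{-1}\max\{\theta|z_1|,\ L^{-1/4}|z_2|,\dots,L^{-1/4}|z_{d-1}|,\ |z_d|\},
\]
with balls $\square_r(x)$. Rescale both the variable and the values of $\bar u_I$ so that $\square_1$ becomes a cube. The rescaled derivatives are bounded by the following multiples of $E_I$, where $1<i,k<d$:
\[
\begin{array}{c|ccc}
&\partial_1&\partial_k&\partial_d\\\hline
\bar u_1&\theta L^{-1/2}&\theta^2L^{1/4}&\theta\\
\bar u_i&\theta L^{-1/4}&\theta^2&\theta L^{-1/4}\\
\bar u_d&\theta&\theta^2L^{1/4}&\theta L^{-1/2}
\end{array}
\]
A function $f$ on a cube can be written as a constant plus $f^{(\infty)}+f^{(2)}+f^{(1)}$, where
\begin{equation}\label{eq:GN}
\|f^{(\infty)}\|_{L^\infty}\lesssim\|\nabla f\|_{L^1},\quad\|f^{(2)}\|_{L^2}^2\lesssim\|\partial_1f\|_{L^1}\|\partial_df\|_{L^1},\quad\|f^{(1)}\|_{L^1}\lesssim\sum_{1<k<d}\|\partial_kf\|_{L^1}.
\end{equation}
Indeed, let $f^{(1)}$ be $f$ minus its average in $z_2,\dots,z_{d-1}$. The two one-variable marginals of that average make up $f^{(\infty)}$. The remainder $f^{(2)}$ has mean zero on all lines in the directions $e_1$ and $e_d$. So $|f^{(2)}|^2\le\int|\partial_1f^{(2)}|\di z_1\int|\partial_df^{(2)}|\di z_d$, as in Gagliardo's inequality.

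Call a marker \emph{relevant} if its last cell is regular and it starts that cell within $\theta R/2$ of $\cS$. By Lemma~\ref{lem:structure} and Poincar\'e's inequality, we may assume that each relevant marker satisfies
\[
\mathsf E\coloneqq\sum_I\fint_{\square_{10}(x_I)}E_I\lap M,\qquad\sum_I\Big|\bar u_I(x_I)-\fint_{\square_1(x_I)}\bar u_I\Big|_\square\lap\theta M .
\]
Two such markers of a cell then move by $o(1)$ relative to each other in $|\cdot|_\square$, as long as their distance is at most $5$. In each cell choose a maximal family of them that is $1$-separated at the start, giving priority to those with a later last step. Every relevant marker stays within distance $2$ of a chosen one. In each step, the boxes $\square_{10}(x_I)$ of the living chosen markers have bounded overlap. Hence $\sum|\square_1|\,\mathsf E\lap M$, the sum being over all chosen markers.

An ordinary intruder that comes within $2s''$ of a relevant marker must cross from outside $\square_9$ into $\square_3$ around a chosen one. Apply \eqref{eq:GN} to each component on $\square_{10}(x_I)$. The parts $f^{(\infty)}$ and the marker's own motion account for a total displacement $\lap\theta M=o(1)$. So the parts $f^{(2)}$ and $f^{(1)}$ must sum to $\gtrsim1$ along the path of the intruder. By the table, Minkowski's inequality and Chebyshev's inequality, such intruders have measure
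\[
\lesssim|\square_1|\big((\theta L^{-1/4}\mathsf E)^2+\theta^2L^{1/4}\mathsf E\big).
\]
Set $\tau'=\tau$ for the relevant markers and for those whose last cell is trivial. For the others let $\tau'$ be the start of the last cell. Then
\[
\mathfrak m\lap\frac{M\ell}{\sqrt L}+L^{1/4}\ell\lesssim K^{-1-\eta}M .
\]
The part of $\Omega_{j+1}(Z')$ not covered by \eqref{eq:principle} lies, together with its $s''$-neighborhood, in the sets $B_{3R}\setminus\cS$ of regular cells and in the balls $B_{3R}$ of the other nontrivial cells. By \eqref{eq:reverse}, its $\tilde\mu$-measure is $\lesssim K^{-\gamma}M$. Since $M$ is large, the proposition follows in this case.

\subsubsection*{Case 3: $M>K^{-\eta/2}/\ell$}
Here we use a commutator argument in the style of \cite{DPL89}. We shall show that
\begin{equation}\label{eq:goal3}
\sum_{\text{regular cells}}\int_\cS g\lesssim K^{-\gamma}M .
\end{equation}
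Granting this, we stop each marker at the start of its last cell when that cell is nontrivial. Then $\mathfrak m=0$, and we conclude by \eqref{eq:principle} and \eqref{eq:reverse} as in Case~2.

Fix a regular cell. Put $D=(\theta\sqrt L)^{-1}$, so that $L\le D\le K^2$, and let
\[
|z|_\diamond=s^{-1}\max\{|z_1|/D,\ |z_2|/\sqrt D,\dots,|z_{d-1}|/\sqrt D,\ |z_d|\}.
\]
After the corresponding rescaling, every derivative of $\bar u_I$ except $\partial_d\bar u_1$ is $\lesssim E_I/(DL)$. Choose $\bar r=K^{C\gamma}s$ with $\bar r\,e_d\cdot\ax\ge4s$.

Consider the particles which, at every step of the cell up to $I$, lie in a ball $2\Gamma_r(x)$ with $s'\le r\le\bar r$ and with $x$ a living marker. This family decreases with $I$ and contains no ordinary intruder. Let $\cM_I$ be the set it occupies at step $I$. Let $\Psi$ be a smooth probability density adapted to the unit $\diamond$-ball and bounded below on its half, and put $\zeta_I=\Psi*\mathbf 1_{\cM_I}$.

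Call a point $z$ \emph{free} if the segment $z+[0,\bar r/2]\ax$ stays at distance at least $2s'$ from the living markers. Let $\mathcal B_I$ be the set of points that are neither free nor in $\cM_I$. We claim that $\mathcal B_I$ has density $\lap1/K$ in every cube of side $s$. Indeed, if $z$ is not free, there are two possibilities. The first is that $z\in\Gamma_r(x)$ for a living marker $x$ and some $r\in[s',\bar r]$. Then $z\in\cM_I$, unless its particle belongs to one of the sets $\cL_{r'}$ used in the proof of Lemma~\ref{lem:wall}(ii), and these have density $\lap1/K$ by \eqref{eq:leak}. The second is that the segment comes close to the markers only within distance $2s'/\beta$ of $z$. Such points have density $\lesssim1/Q$ on each line parallel to $\ax$. This proves the claim.

Let $z^+$ denote the position at the end of the step of the particle at $z$. Since the flow preserves measure and the family decreases,
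\[
\zeta_{I+1}(z^+)-\zeta_I(z)\le\int_{z'\notin\cM_I}\big(\Psi(z-z')-\Psi(z^+-z'^+)\big)_+\di z',
\]
where $I+1$ is the next step. Only points outside $\cM_I$ appear here, and this is what removes the shear on the front. Up to the negligible errors ${\rm err}_I$, the right-hand side is bounded by a constant times
\[
\mathcal R_I(z)\coloneqq\fint_{|z-z'|_\diamond\le1}\mathbf 1_{\{z'\notin\cM_I\}}|\bar u_I(z)-\bar u_I(z')|_\diamond\di z' .
\]
We integrate $\mathcal R_I$ over the points $z\notin\cM_I$ within $2\theta R/3$ of $\cS$. Integrals of $E_I$ below are taken over the $\theta R$-neighborhood of $\cS$.

The components other than $\bar u_1$ contribute $\lesssim\int E_I/(DL)$, by Poincar\'e's inequality. For $\bar u_1$, suppose first that $z$ and $z'$ are both free. Start from the one with the smaller last coordinate, move along $\ax$ to the level of the other, and then move orthogonally to $e_d$. On the first segment $\bar g_I$ is an average of $g_I$ over $F_I$, so this segment contributes $\lap\sigma_I/D$. The second contributes $\lesssim\int E_I/(DL)$. Suppose next that one of the points lies in $\mathcal B_I$. We compare $\bar u_1$ at that point with its mean on a cube of side $s$ containing it. By the claim and the Sobolev inequality, these pairs contribute $\lap K^{-1/d}\int E_I/D\le\int E_I/(DL)$. Altogether,
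\begin{equation}\label{eq:comm}
\sum_I\int\mathcal R_I\lap\frac w{DL}.
\end{equation}

Let $\chi$ be a cutoff between the $\theta R/4$- and $\theta R/2$-neighborhoods of $\cS$, and follow $\chi\zeta_I$ along an ordinary intruder. By the definition of $\cN$, it vanishes at the start of the cell. When $\zeta_I>0$, the intruder is within $\Lambda$ of a living marker and outside $\cW$, hence within $O(\Lambda)$ of $G_I$. The integral of $|\bar u_I|$ over this layer is $\lesssim\Lambda R^dk_I$. Since $|\nabla\chi|\lesssim1/(\theta R)$, the increments due to $\chi$ are negligible. By \eqref{eq:comm}, for any fixed $c>0$, the ordinary intruders that ever reach $\chi\zeta_I\ge c$ in some regular cell have measure
\[
\lap\frac M{DL}=\sqrt{\frac{M\ell}L}\le K^{-1-3\eta/4}M .
\]
The function $\zeta_I$ is Lipschitz at scale $s$, and ordinary intruders move by $o(s)$ during a step. So \eqref{eq:Hall} and \eqref{eq:gmu} give
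\[
\sum\int_{\cS\cap\{\zeta_I\ge2c\}}g_I\lesssim K^{-\eta/2}M .
\]

It remains to treat the set where $\zeta_I<2c$. Let $\mathcal V=\{v\perp e_d:|v|_\diamond\le1/4\}$. For each living marker $x$, the set $\cM_I$ contains most of $\Gamma_{s/10}(x)$. We can therefore fix $c$ so small that the following holds. If $\zeta_I<2c$ somewhere in $B_{s/50}(z)$, then for at least half of the $v\in\mathcal V$ the point $z+v$ is at distance at least $s/20$ from the living markers. The function $g^*=\varphi_{s/100}*\bar g_I$ has mass at most $\sigma_I$ at such points. Comparing $\bar g_I$ with $\partial_d\bar u_1$, we see that near $\cS$ a translation by $v\in\mathcal V$ changes $g^*$ by $O(L^{-1/2}\int E_I)$ in $L^1$. Hence
\[
\sum_I\int_{\cS\cap\{\zeta_I<2c\}}g_I\lesssim\sum_I\Big(\sigma_I+L^{-1/2}\int E_I\Big)\lap\frac w{\sqrt L}.
\]
This proves \eqref{eq:goal3}, and with it the proposition. \qed

\subsection{Proof of Theorem~\ref{thm:flow}}\label{subsec:end}

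We have shown that \eqref{HP} fails for every smooth $b$, once $|h|<h_0(d,\alpha)$. Since $2/K=|\log|h||^{-\alpha}$, this is \eqref{eq:main} for $X_1^{-1}$. Reversing time gives \eqref{eq:main} for $X_1$.

For general $b$, mollify in space and time, which does not increase the cost. We use the stability theorem for flows \cite{A04,AC14}: if smooth divergence-free fields converge in $L^1$ to a field in $L^1_tBV_x$, then their flows converge in measure to the flow of the limit. The set in \eqref{eq:main} is defined by a strict inequality, so the bound passes to the limit. \qed

\subsection{Propagation of regularity and mixing}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
We have $u_t=u_0\circ X_t^{-1}$, and $X_t^{-1}$ is the time-one map of a field of cost at most $\cK(b)$. Let $f=\varphi_\rho*u_0$ with $\rho=|h|^{1/4}$. Then $\|u_0-f\|_{L^1}\lesssim\rho|Du_0|(\T^d)$ and $\Lip f\lesssim\|u_0\|_{L^\infty}/\rho$. Theorem~\ref{thm:flow} gives
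\[
\|u_t(\cdot+h)-u_t\|_{L^1}\le2\|u_0-f\|_{L^1}+|h|^{1/2}\Lip f+\frac{2\|u_0\|_{L^\infty}\cK(b)}{|\log|h||^\alpha},
\]
which is (i).

For (ii), let $u_0$ be the indicator function of the half torus. If $b$ mixes to scale $\eps$, then
\[
\fint_{B_\eps}\fint_{B_\eps}\|u_1(\cdot+y)-u_1(\cdot+y')\|_{L^1}\di y\di y'\ge2\kappa(1-\kappa).
\]
So $\|u_1(\cdot+h)-u_1\|_{L^1}\ge2\kappa(1-\kappa)$ for some $0<|h|\le2\eps$. For small $\eps$, part (i) gives $\cK(b)\ge c(\kappa)|\log\eps|^\alpha$.
\end{proof}

\end{document}
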